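# Sharp and computable prediction in linear regression without design conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The LASSO and the computable versions of folded concave penalization owe their fast rates to conditions on the design that best subset selection does not need. We show that prediction requires no such condition when the coefficients are independent draws from known bounded distributions. For every design, we construct an estimator whose risk is at most $(2+\eta)\sigma^2$ times the mutual information between the coefficients and the response, up to a negligible term. This is the bound that the I-MMSE identity gives for the posterior mean, and no estimator can improve the constant 2. The running time is quasi-polynomial. For a random support of expected size $s$, the bound gives the minimax risk $2\sigma^2s\log(p/s)$, constant included, on every design. It does so in polynomial time when the signals are of the order of the noise threshold. As an initial value for the local linear approximation algorithm, the estimator yields the oracle estimator with the inverse restricted eigenvalue in the signal requirement replaced by its square root.

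## 1. Introduction

Folded concave penalties [Fan and Li (2001), Zhang (2010)] were introduced to obtain the accuracy of subset selection at an affordable cost. Fan, Xue and Zou (2014) showed that the local linear approximation (LLA) algorithm finds the oracle estimator as soon as it has a good initial value. In linear regression they obtained one from the LASSO, under the restricted eigenvalue condition of Bickel, Ritov and Tsybakov (2009). Later analyses of computed local solutions weakened other assumptions but kept a condition of this type [Wang, Liu and Zhang (2014), Loh and Wainwright (2017), Fan et al. (2018)].

Subset selection needs no such condition. Its prediction risk is $O(\sigma^2s\log(ep/s))$ on every design [Birgé and Massart (2001)]. In the worst case the difference is real. Under complexity assumptions, efficient algorithms with sparse output cannot avoid dependence on the conditioning of the design [Zhang, Wainwright and Jordan (2014), Lin, Mirrokni and Woodruff (2026)]. The hard instances, however, have coefficients that are tailored to the design. This leaves a basic question: how well can one predict efficiently when the design is arbitrary and the coefficients are typical?

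Most results for random coefficients still restrict the design. Candès and Plan (2009) assume incoherence, message passing theory assumes a random matrix [Bayati and Montanari (2011)], and mean-field theory assumes weak interactions between columns [Mukherjee and Sen (2022)]. The closest work is that of Chandrasekaran, Meka and Stavropoulos (2025), who treat every design with a random support. Their polynomial-time algorithm allows arbitrary values on the support and sub-Gaussian noise. For normalized columns and signal, its mean squared prediction error is of order $\sigma s(s+\sqrt{\log p})/\sqrt n$, times a factor doubly logarithmic in a condition number. The statistical benchmark is $\sigma^2s\log(p/s)/n$.

In this paper we reach that benchmark, with the sharp constant, for every design. The general result does not involve sparsity. For any known bounded product prior, a quasi-polynomial-time estimator has risk at most $(2+\eta)\sigma^2I(\beta^\star;y)$, up to a negligible term.

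The estimator improves itself recursively. It reruns the previous estimator with one coordinate changed, and uses the resulting changes in the error as a new dictionary. If these changes are large, then exponential weights [Vovk (1990)] on this dictionary must improve the fit, since otherwise the weights would learn more about $\beta^\star$ than the data contain. If the changes are small, then the risk is already small. The second implication is modeled on the monotonicity of entropy in the central limit theorem [Artstein et al. (2004)], in particular on the proofs of Tulino and Verdú (2006) and Courtade (2016). Like those proofs, ours uses variance-drop inequalities [Efron and Stein (1981), Dembo, Kagan and Shepp (2001)]. The recursion is stabilized by adding artificial signal and by regularized averaging, as in Azoury and Warmuth (2001).

The result has limits. The noise is Gaussian with known variance, and the prior must be known or belong to a known list. The estimator is not sparse, and the exponents in its running time make it a theoretical construction. Our corollary on exact selection still assumes a restricted eigenvalue.

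Throughout, $|\cdot|$ is the Euclidean norm, and entropy $H$ and mutual information $I$ are in nats. The letter $C$ denotes absolute constants, and $C_\eta$ denotes constants that depend only on $\eta$. Running time counts real arithmetic operations, exponentials, Gaussian and uniform random draws, and evaluations of the prior distribution functions.

## 2. Main results

Consider the model
$$
y=X\beta^\star+\sigma\varepsilon,\qquad \varepsilon\sim N(0,I_n),
$$
where $X$ is any $n\times p$ matrix, with columns $x_{(j)}$, and $\sigma>0$ is known. Our only assumption is the following.

**(A1)** The coordinates of $\beta^\star$ are independent of each other and of $\varepsilon$, and they have known distributions on $[-B,B]$.

Define
$$
\mathcal I=I(\beta^\star;y),\qquad \mathcal V=E|X(\beta^\star-E\beta^\star)|^2,\qquad D=n+p+B\max_j|x_{(j)}|/\sigma .
$$

**Theorem 1.** *Let $\eta\in(0,1)$ and $\delta\in(0,1/3]$. Under (A1), a randomized algorithm computes $\hat\beta$ with*
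$$
E|X(\hat\beta-\beta^\star)|^2\le(2+\eta)\sigma^2\mathcal I+\delta(\mathcal V+\sigma^2)
$$
*in time $(D/\delta)^{C_\eta\log^8(1/\delta)}$.*

**Remark 1.** For fixed $\eta$ and $\delta$ the time is polynomial. Since $\mathcal V\le\sigma^2D^4$, the choice $\delta=D^{-5}$ makes the second term at most $2\sigma^2/D$, and the time is then $\exp(C_\eta\log^9D)$. No eigenvalue of $X$ enters either the risk or the time.

**Remark 2.** Let $\mathcal R(\rho)$ be the Bayes prediction risk when the noise variance is $\sigma^2/\rho$. The I-MMSE identity [Guo, Shamai and Verdú (2005)] states that
$$
2\sigma^2\mathcal I=\int_0^1\mathcal R(\rho)\,d\rho. \tag{1}
$$
Thus, for each design and each prior, our estimator essentially matches the Bayes risk averaged over the noisier versions of the same problem.

**Remark 3.** The constant 2 cannot be lowered, even with unlimited computation. Take $X=I_p$ and $\sigma=1$. Let $\beta_j^\star=b$ with probability $s/p\to0$, and $\beta_j^\star=0$ otherwise, where $b^2=2(1-c)\log(p/s)$ and $c\in(0,1)$ is fixed. When $\beta_j^\star=b$, its posterior odds are $\{s/(p-s)\}\exp(b^2/2+b\varepsilon_j)$, which tend to zero in probability. The Bayes risk is therefore at least $(1-o(1))sb^2$, whereas $\mathcal I\le s\log(ep/s)$.

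We now describe the estimator. Section 4.1 reduces the problem to $\sigma=1$ and integer coefficients. In that setting, write $A$ for the design, $a_j$ for its columns, $\mu_j$ for the law of the $j$th coefficient, and $v=A\beta$. The coefficients are bounded by an integer $B_0$, and $B_0\sum_j|a_j|\le V$ for a known $V\ge1$.

*Parameters.* Choose $\theta\le1/10$ such that $1/\theta$ is an integer and
$$
2e^\theta(1+\theta)^2/(1-\theta)\le2+\eta .
$$
Put $\xi=\theta\delta(\mathcal V+1)/14$. Let $G$ and $m$ be the least positive integers with
$$
2\mathcal V(1+\theta)^{1-G}\le\xi,\qquad \{1+\theta/(2G)\}^m\ge1+2\mathcal V/\xi .
$$
Set
$$
M=2m/\theta^2,\qquad N=mM,\qquad\gamma=1/M,\qquad\zeta=1/(\theta M^2),\qquad K=(34p)^NV .
$$
Then $N\le C_\eta\log^4(1/\delta)$. Finally, let $\tau=\lceil Cp^4K^4(1+\xi^{-2})\rceil$ for a large $C$, and define
$$
T=G\tau,\qquad\rho_t=(1+\theta)^{(t-T)/\tau},\qquad\Delta_t=\rho_{t+1}-\rho_t .
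$$
Note that $\sum_{t<T}\Delta_t\le1$ and $\Delta_{t+\tau}=(1+\theta)\Delta_t$.

*Auxiliary models.* At *level* $\ell\in\{0,\dots,N\}$, the integers $\log_2\nu_j$ are independent $\mathrm{Binomial}(\ell,2\zeta)$ variables. Given $\nu$, the $\beta_j$ are independent, and $\beta_j$ has the convolution law $\mu_j^{*\nu_j}$. We observe $\nu$ and
$$
Y_t=\rho_tv+W(\rho_t),\qquad t=0,\dots,T,
$$
where $W$ is an independent standard Brownian motion in $\mathbb R^n$. At every level,
$$
E\nu_j\le(1+2\zeta)^N\le e^\theta .
$$
Level 0 is the original problem. There $Y_T=y$, and the earlier $Y_t$ can be simulated from $y$ by a Brownian bridge.

A *rule* is a family $f=(f_t)_{t<T}$ of bounded $\mathbb R^n$-valued functions $f_t(\nu,Y_0,\dots,Y_t)$. Its *error* is the process $e=v-f$, and its risk at time $t$ is $R_t(e)=E|e_t|^2$. Each rule is implemented by a *sampler*, which is a randomized procedure whose output is bounded and has mean $f_t$. We use four operations.

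*(i) Descent.* At level $\ell$, draw independent $b_j\sim\mathrm{Bernoulli}(2\zeta)$. Let $\tilde\beta_j$ be $b_j$ times a fresh draw from $\mu_j^{*\nu_j}$, and put $\nu_j'=2^{b_j}\nu_j$. Then $(\nu',\beta+\tilde\beta,W)$ follows the model at level $\ell+1$. For a process $z$ at that level, define
$$
Pz=E[z\mid\nu,\beta,W].
$$
If $z$ is $\alpha$ times the signal minus a rule $g$, then $Pz=\alpha v-\tilde g$ for a rule $\tilde g$. To sample $\tilde g$, add $\rho_tA\tilde\beta$ to each $Y_t$, run $g$ with $\nu'$, and subtract $\alpha A\tilde\beta$.

*(ii) Correction.* Let $z=\alpha v-g$ with $0\le\alpha\le1$, and let $e=v-f$. For $c$ in the support of $\mu_j^{*\nu_j}$, define
$$
d_t(j,c)=E_{c'}\big[\alpha(c-c')a_j-g_t(\nu,Y)+g_t(\nu,Y')\big],\qquad Y'_r=Y_r+\rho_r(c'-c)a_j,
$$
where $c'\sim\mu_j^{*\nu_j}$. Let $\hat d_t(j,c)$ and $\hat f_t$ be averages of $\tau$ fresh unbiased samples of $d_t(j,c)$ and $f_t$. Starting from $w_0(j,\cdot)=\mu_j^{*\nu_j}$, compute
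$$
\hat h_t=\sum_{j,c}w_t(j,c)\hat d_t(j,c)
$$
and update the probability vector $w_t(j,\cdot)$ for each $j$ by
$$
w_{t+1}(j,c)\propto w_t(j,c)\exp\Big[\hat d_t(j,c)^\top\{Y_{t+1}-Y_t-\Delta_t(\hat f_t+\gamma\hat h_t)\}-\tfrac12\Delta_t|\hat d_t(j,c)|^2\Big].
$$
This procedure samples a rule $h=h(z,e)$, defined as the mean of $\hat h$ over the internal randomness.

*(iii) Delay.* For an error $e=v-f$, let $(Qe)_t=e_t$ when $t<\tau$, and let
$$
(Qe)_{t+\tau}=E[e_t\mid\nu,\beta,W(\rho_{t+\tau})]-E[e_t\mid\nu].
$$
This is the error of the rule $E[f_t\mid\nu,Y_{t+\tau}]+E[e_t\mid\nu]$. We sample the first term by redrawing the path as a Brownian bridge ending at $Y_{t+\tau}$, and the second by simulating the model.

*(iv) Comparison.* Given two errors $e$ and $e'$, estimate their risks at each time by simulation, to within $\gamma\xi/4$. Define $(e\wedge e')_t=e'_t$ if its estimated risk is lower by at least $\gamma\xi/2$, and $(e\wedge e')_t=e_t$ otherwise. These choices are made once, before the data are seen. When the estimates are accurate,
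$$
R_t(e\wedge e')\le\min\{R_t(e),\,R_t(e')+\gamma\xi\}. \tag{2}
$$

Every process in Algorithm 1 is a known multiple of $v$ minus a rule. The algorithm stores only the sampler of that rule.

> **Algorithm 1.**
>
> 1. At level $N$, set $u=v-E[v\mid\nu]$.
> 2. Repeat the following *epoch* $m$ times, each time with $u_0=u$ and $\Sigma_0=0$.
>    - (2.a) For $i=1,\dots,M$, descend one level and set
>    $$e_i=Pu_{i-1},\qquad z_i=\frac{P\Sigma_{i-1}}{\theta M+i-1},$$
>    $$u_i=e_i\wedge\{e_i-\gamma h(z_i,e_i)\},\qquad \Sigma_i=P\Sigma_{i-1}+e_i .$$
>    - (2.b) Set $u=u_M\wedge Q(\Sigma_M/M)$.
> 3. At level 0, write $u=v-f$ and evaluate each $f_t$ by averaging $\tau$ runs of its sampler. Average the results over $T-\tau\le t<T$ with weights proportional to $\Delta_t$. Project this average onto $\{Ab:|Ab|\le V\}$, and return a corresponding coefficient vector.

## 3. Theoretical examples

### 3.1. Sparse linear regression

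**(A2)** $\beta_j^\star=Z_jU_j$, where $Z_j\sim\mathrm{Bernoulli}(s/p)$ with $1\le s\le p$. The $U_j$ have known distributions on $[-B,B]$. All these variables and $\varepsilon$ are independent.

Let
$$
\chi=\max_j\min\Big\{H(U_j),\ \tfrac12\log\big(1+\mathrm{Var}(U_j)|x_{(j)}|^2/\sigma^2\big)\Big\},\qquad\bar{\mathcal I}=s\{\log(ep/s)+\chi\},
$$
where $H(U_j)=\infty$ if $U_j$ is not discrete.

**Corollary 1.** *Under (A2), for every design, an estimator with*
$$
E|X(\hat\beta-\beta^\star)|^2\le(2+\eta)\sigma^2\bar{\mathcal I}
$$
*can be computed in time $\exp(C_\eta\log^9D)$. If $E(U_j^2)|x_{(j)}|^2\le C_0\sigma^2\log(ep/s)$ for all $j$, the time is polynomial in $D$, with an exponent that depends only on $\eta$ and $C_0$.*

Suppose that $p/s\to\infty$ and $\chi=o(\log(p/s))$. The latter holds for signals with a bounded number of possible values, whatever their size. It also holds throughout the polynomial-time regime of the corollary. The bound is then
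$$
(2+\eta+o(1))\,\sigma^2s\log(p/s).
$$
Up to $\eta$, this is the minimax risk for an orthogonal design [Donoho et al. (1992)]. For general bounded $U_j$, the bound is $O(\sigma^2s\log D)$.

**Remark 4.** The trivial estimate $y$ has risk $n\sigma^2$, so the bound becomes informative once $n$ exceeds about $2s\log(p/s)$. For Gaussian designs, this is the sample size at which $\ell_1$ minimization begins to succeed [Donoho and Tanner (2009)], and below which recovery is believed to be hard [Gamarnik and Zadik (2022)]. Corollary 1 shows that, for denoising $X\beta^\star$, no design needs more observations than this.

### 3.2. Unknown sparsity and signal distribution

**Corollary 2.** *Suppose that the law of $\beta^\star$ is an unknown member of a known list of $k$ priors, each satisfying (A1). An estimator with*
$$
E|X(\hat\beta-\beta^\star)|^2\le(2+\eta)\sigma^2\mathcal I+C_\eta\sigma^2\log(2k)
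$$
*can be computed in time $k\exp(C_\eta\log^9D)$. Here $\mathcal I$ is evaluated under the true prior.*

For example, not knowing the integer $s$ in (A2) costs $O(\sigma^2\log p)$. This leaves the constant 2 unchanged when $s\to\infty$.

### 3.3. The oracle estimator

Assume (A2) and $|x_{(j)}|^2\le n$ for all $j$, and let $\mathcal A$ be the support of $\beta^\star$. Fix $\pi\in(0,1/2)$ and $\kappa\in(0,1]$, and suppose that the following condition holds with probability at least $1-\pi$.

**(C1)** $|Xb|^2\ge n\kappa|b|^2$ whenever $\|b_{\mathcal A^c}\|_1\le3\|b_{\mathcal A}\|_1$.

Let $\hat\beta$ be the estimator of Corollary 1, with any fixed $\eta$. Put $r^2=3\sigma^2\bar{\mathcal I}/\pi$ and
$$
\hat\beta^{\rm initial}\in\arg\min\{\|b\|_1:|X(b-\hat\beta)|\le r\}.
$$
Consider the SCAD or MCP penalty with concavity parameter $a$. Set $a_1=1$ for the SCAD and $a_1=1-1/a$ for the MCP.

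**Corollary 3.** *Let $\lambda=2r/\sqrt{n\kappa}$. Then $|\hat\beta^{\rm initial}-\beta^\star|\le\lambda$ with probability at least $1-2\pi$. If also $|U_j|>(a+1)\lambda$ almost surely for all $j$, then the LLA algorithm started at $\hat\beta^{\rm initial}$ converges to the oracle least squares estimator after two iterations, with probability at least*
$$
1-2\pi-4p\exp(-6a_1^2\bar{\mathcal I}/\pi).
$$

**Remark 5.** For fixed $\pi$ and $\log D=O(\log p)$, signals of size $\sigma\sqrt{s\log p/(n\kappa)}$ suffice. Corollary 3 of Fan, Xue and Zou (2014) requires $\sigma\kappa^{-1}\sqrt{s\log p/n}$. The multistep analyses cited in Section 1 remove the factor $\sqrt s$ by other means, so our gain concerns badly conditioned designs. We do not know whether (C1) can be replaced by identifiability alone.

## 4. Technical proofs

### 4.1. Reduction to integer coefficients

Rescale so that $\sigma=1$, and assume $X\ne0$. Put
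$$
V=1+pB\max_j|x_{(j)}|\le D^2,\qquad \omega=\delta/(50V^2).
$$
Round each coefficient toward zero to a multiple of $\omega/(p\max_j|x_{(j)}|)$, and absorb this mesh into the columns. This produces the setting of Section 2, with $B_0\le V/\omega$, and it moves $X\beta^\star$ by at most $\omega$.

Given $\beta^\star$, the laws of the response in the original and rounded models are within $\omega$ in total variation, at any noise variance of at least 1. Hence the risks in the two models of any estimator with values in the ball of radius $V$ differ by at most
$$
4V^2\omega+4V\omega\le8V^2\omega .
$$
The Bayes estimators take values in this ball. Thus $\mathcal V$ changes by at most $8V^2\omega$, and by (1), $\mathcal I$ changes by at most $4V^2\omega$. Together these changes add less than $\delta/2$ to the final bound. It therefore suffices to prove, in the rounded model, that Algorithm 1 has risk at most
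$$
(2+\eta)\mathcal I+\tfrac12\delta(\mathcal V+1). \tag{3}
$$

We also record that all samplers are bounded by $K$. At every level, $|v|$ and $|A\tilde\beta|$ are at most $2^NV$. Suppose that the samplers for the rules underlying $u_{i-1}$ and, when $i>1$, $\Sigma_{i-1}/(i-1)$ are bounded by $K'\ge2^NV$. After descent they are bounded by $2K'$. Then $|\hat d|\le6K'$ and $|\hat h|\le6pK'$, so the corrected rule is bounded by $8pK'$. A delay raises this to at most $17pK'$. After $N$ levels the bound is $(17p)^N2^NV=K$, regardless of $\tau$.

### 4.2. Three lemmas

For square-integrable processes at a given level, write
$$
\langle z,e\rangle=\sum_{t<T}\Delta_tE[z_t^\top e_t],\qquad\|z\|^2=\langle z,z\rangle .
$$
Let $E_j$ denote conditional expectation given $(\nu,W,\beta_{-j})$. These operators are commuting orthogonal projections. They give the orthogonal Hoeffding decomposition
$$
z=\sum_{S\subset\{1,\dots,p\}}z^S,\qquad z^S=\prod_{j\in S}(I-E_j)\prod_{j\notin S}E_j\,z .
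$$
Define $L=\sum_j(I-E_j)$, so that $Lz=\sum_S|S|z^S$. Put
$$
\mathcal E(z,e)=\langle Lz,e\rangle,\qquad\mathcal E(z)=\mathcal E(z,z)=\sum_j\|(I-E_j)z\|^2,\qquad\mathcal E_t(z)=E[z_t^\top(Lz)_t].
$$

**Lemma 1.** *For every process $z$, we have $E|(Pz)_t|^2\le E|z_t|^2$ for all $t$, and*
$$
\zeta\,\mathcal E(Pz)\le\|z\|^2-\|Pz\|^2,\qquad\zeta\|LPz\|^2\le\mathcal E(z)-\mathcal E(Pz).
$$

*Proof.* The first claim is Jensen's inequality. For the others, condition on $(\nu,b,W)$. Averaging over $\tilde\beta$ is then a tensor product of the one-coordinate maps
$$
\phi\mapsto E[\phi(\beta_j+\tilde\beta_j)\mid\beta_j].
$$
Each map preserves constants and means, and it is the identity if $b_j=0$. If $b_j=1$, then $\beta_j$ and $\tilde\beta_j$ are i.i.d. For centered $\phi$, the conditional expectations given $\beta_j$ and given $\tilde\beta_j$ are projections onto orthogonal subspaces, and they have equal norms. The map therefore multiplies the second moment of a centered function by at most $1/2$.

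Write $b(S)=\sum_{j\in S}b_j$ and $\psi_b=E[z_t^S\mid\nu,\beta,W,b]$. By the preceding paragraph, for each value of $b$ the function $\psi_b$ is a Hoeffding component indexed by $S$, and
$$
E[2^{b(S)}|\psi_b|^2]\le E|z_t^S|^2 .
$$
The vector $b$ is independent of $(\nu,\beta,W)$, so $(Pz^S)_t=E_b\psi_b$. In particular, $(Pz)^S=Pz^S$. The Cauchy–Schwarz inequality gives
$$
E|(Pz^S)_t|^2\le E[2^{-b(S)}]\,E[2^{b(S)}|\psi_b|^2]\le(1-\zeta)^{|S|}E|z_t^S|^2 .
$$
Since $(1-\zeta)^{-|S|}\ge1+\zeta|S|$, it follows that
$$
\|z^S\|^2-\|Pz^S\|^2\ge\zeta|S|\,\|Pz^S\|^2 .
$$
Sum this over $S$, first with weight 1 and then with weight $|S|$. ∎

**Lemma 2.** *Let $z$, $e$ and $h=h(z,e)$ be as in the correction step of Algorithm 1. Then*
$$
2\mathcal E(z,e)-\mathcal E(z)\le2e^\theta\mathcal I+\gamma^{-1}\big(\|e\|^2-\|e-\gamma h\|^2\big)+\gamma\|Lz\|^2+\xi .
$$

*Proof.* We bound the logarithmic gain
$$
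\Gamma=\sum_jE\log\frac{w_T(j,\beta_j)}{w_0(j,\beta_j)}
$$
from both sides.

*Upper bound.* Each $w_T(j,\cdot)$ is a probability vector computed from $(\nu,Y)$ and independent randomness. By Gibbs' inequality,
$$
\Gamma\le\sum_jI(\beta_j;Y\mid\nu).
$$
Fix $\nu$ and write each $\beta_j$ as a sum of $\nu_j$ independent copies drawn from $\mu_j$. By the chain rule, $I(\beta_j;Y)$ is at most a sum of $\nu_j$ terms. Each term is the information about one copy of coordinate $j$, given the preceding copies.

In such a term, condition further on all other copies of coordinate $j$, and on all but one copy of every other coordinate. These variables are independent of the copy in question, so the information does not decrease. After subtracting them we are left with the original model, in which $Y_T$ is sufficient. Each term is thus at most $I(\beta_j^\star;y)$. The coordinates of $\beta^\star$ are independent, so
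$$
\Gamma\le\sum_jE\nu_j\,I(\beta_j^\star;y)\le e^\theta\mathcal I. \tag{4}
$$

*Lower bound.* Put $r_t=v-\hat f_t-\gamma\hat h_t$. Then
$$
Y_{t+1}-Y_t-\Delta_t(\hat f_t+\gamma\hat h_t)=\Delta_tr_t+W(\rho_{t+1})-W(\rho_t).
$$
The Brownian increment is independent of $\beta$, $w_t$, $\hat d_t$ and $r_t$. Also $|\hat d_t|\le4K$ and $|r_t|\le6pK$.

Let $C_{t,j}$ be the normalizing constant in the update of $w_t(j,\cdot)$. Apply Jensen's inequality to the Brownian increment, and then Hoeffding's lemma to the sum over $c$. This gives
$$
\begin{aligned}
E\log C_{t,j}&\le E\log\sum_cw_t(j,c)\exp\{\Delta_t\hat d_t(j,c)^\top r_t\}\\
&\le\Delta_tE\sum_cw_t(j,c)\hat d_t(j,c)^\top r_t+288\,p^2K^4\Delta_t^2 .
\end{aligned}
$$
Summing over $j$ and $t$, and using $\sum_t\Delta_t^2\le1/\tau$, we obtain
$$
\Gamma\ge\sum_t\Delta_tE\Big[\Big\{\sum_j\hat d_t(j,\beta_j)-\hat h_t\Big\}^\top r_t-\frac12\sum_j|\hat d_t(j,\beta_j)|^2\Big]-\frac{288p^3K^4}{\tau}.
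$$

Replacing $\beta_j$ by $c'$, with $W$ fixed, adds $\rho_r(c'-\beta_j)a_j$ to each $Y_r$. Hence the definition of $d_t$ gives the key identity
$$
d_t(j,\beta_j)=(I-E_j)z_t .
$$
The Monte Carlo errors in $\hat d_t(j,\beta_j)$ and $\hat f_t$ have root mean square at most $4K/\sqrt\tau$. Replacing these two quantities by their means, while keeping $\hat h_t$, changes the lower bound for $\Gamma$ by at most $Cp^2K^2/\sqrt\tau$. By the choice of $\tau$,
$$
\Gamma\ge\langle Lz-\hat h,\,e-\gamma\hat h\rangle-\tfrac12\mathcal E(z)-\xi/2, \tag{5}
$$
where the inner product now also averages over the internal randomness. Expanding the squares shows that
$$
\langle Lz-\hat h,\,e-\gamma\hat h\rangle=\mathcal E(z,e)-\frac{\|e\|^2-\|e-\gamma\hat h\|^2}{2\gamma}+\frac\gamma2\|\hat h-Lz\|^2-\frac\gamma2\|Lz\|^2 .
$$
Drop the nonnegative third term, and note that $\|e-\gamma h\|\le\|e-\gamma\hat h\|$ by Jensen's inequality. The lemma now follows from (4) and (5). ∎

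**Lemma 3.** *For every error $e$ and every $t<T-\tau$,*
$$
(1+\theta)R_{t+\tau}(Qe)\le R_t(e)+\theta\,\mathcal E_t(e).
$$

*Proof.* Decompose orthogonally
$$
e_t=E[e_t\mid\nu]+\phi+\psi,\qquad \phi=E[e_t\mid\nu,\beta]-E[e_t\mid\nu].
$$
Since $W$ is independent of $(\nu,\beta)$, we have $\phi=E[e_t-e_t^\emptyset\mid\nu,\beta]$. Therefore
$$
E|\phi|^2\le\sum_{S\neq\emptyset}E|e_t^S|^2\le\mathcal E_t(e).
$$

Given $(\nu,\beta)$, the term $\psi$ is a centered function of $W$ on $[0,\rho_t]$. By the Markov property, conditioning it on $W(\rho_{t+\tau})$ is the same as conditioning first on $W(\rho_t)$ and then on $W(\rho_{t+\tau})$. These two Gaussian vectors have squared correlation $1/(1+\theta)$ in each coordinate. By the Hermite expansion, the second conditioning multiplies the second moment of a centered function by at most $1/(1+\theta)$. Thus
$$
(1+\theta)R_{t+\tau}(Qe)\le(1+\theta)E|\phi|^2+E|\psi|^2\le R_t(e)+\theta\,\mathcal E_t(e).
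$$
This proves the lemma. ∎

### 4.3. Proof of Theorem 1: the risk

Assume for now that all comparisons satisfy (2). By (2) and Lemma 1, the risk of $u$ at each time never increases during the algorithm. Initially it is at most $e^\theta\mathcal V\le2\mathcal V$.

Consider one epoch, and let $u'$ be its output. Put
$$
\Phi=\|u_0\|^2,\qquad \Phi'=\|u'\|^2,\qquad \bar e=\Sigma_M/M .
$$
The process $\bar e$ is the average of the errors $P^{M-i}e_i$. It is therefore the error of a rule, and by convexity,
$$
R_t(\bar e)\le R_t(u_0)\qquad\text{for all }t. \tag{6}
$$

*Step 1: bounding $\mathcal E(\bar e)$.* Let $\Psi_i=\mathcal E(\Sigma_i)/(\theta M+i)$. Fix $i$ and write $k=\theta M+i-1$, so that $\Sigma_i=kz_i+e_i$. Expanding the quadratic form gives
$$
\Psi_i=k\mathcal E(z_i)+\frac k{k+1}\{2\mathcal E(z_i,e_i)-\mathcal E(z_i)\}+\frac{\mathcal E(e_i)}{k+1}. \tag{7}
$$
We have $\zeta k\ge\zeta\theta M=\gamma=1/M$. Lemma 1 therefore bounds the first and last terms:
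$$
k\mathcal E(z_i)=\frac{\mathcal E(P\Sigma_{i-1})}k\le\Psi_{i-1}-\gamma\|Lz_i\|^2,\qquad\frac{\mathcal E(e_i)}{k+1}\le M\big(\|u_{i-1}\|^2-\|e_i\|^2\big).
$$
By Lemma 2 and (2),
$$
2\mathcal E(z_i,e_i)-\mathcal E(z_i)\le2e^\theta\mathcal I+2\xi+M\big(\|e_i\|^2-\|u_i\|^2\big)+\gamma\|Lz_i\|^2 .
$$
The right side is nonnegative, so it also bounds the middle term of (7). When the three bounds are added, the terms in $\|Lz_i\|^2$ cancel, leaving
$$
\Psi_i\le\Psi_{i-1}+2e^\theta\mathcal I+2\xi+M\big(\|u_{i-1}\|^2-\|u_i\|^2\big).
$$
Sum over $i$, using $\Psi_0=0$ and $\|u_M\|^2\ge\Phi'$. Since $\mathcal E(\bar e)=(1+\theta)\Psi_M/M$, we get
$$
\mathcal E(\bar e)\le(1+\theta)\big(2e^\theta\mathcal I+2\xi+\Phi-\Phi'\big). \tag{8}
$$

*Step 2: bounding the risk on each window of time.* For $0\le r\le T-\tau$, define
$$
\Lambda_r=\sum_{t=r}^{r+\tau-1}\Delta_tR_t(u'),\qquad\Lambda=\max_r\Lambda_r .
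$$
The choice of $G$ gives $\Lambda_0\le2\mathcal V\rho_\tau\le\xi$. By (2), Lemma 3 and (6),
$$
\Delta_{t+\tau}R_{t+\tau}(u')\le\Delta_tR_t(u_0)+\theta\Delta_t\mathcal E_t(\bar e)+\Delta_{t+\tau}\xi .
$$
All the differences $R_t(u_0)-R_t(u')$ are nonnegative. Hence
$$
\begin{aligned}
\Lambda_r&=\Lambda_0+\sum_{t<r}\{\Delta_{t+\tau}R_{t+\tau}(u')-\Delta_tR_t(u')\}\\
&\le2\xi+(\Phi-\Phi')+\theta\,\mathcal E(\bar e).
\end{aligned}
$$
Together with (8) and $\theta\le1/10$, this yields
$$
\Lambda\le2\theta(1+\theta)e^\theta\mathcal I+2(\Phi-\Phi')+3\xi. \tag{9}
$$

*Step 3: choosing an epoch.* The quantity $\|u\|^2+\xi$ starts at no more than $2\mathcal V+\xi$ and never falls below $\xi$. By the choice of $m$, some epoch satisfies
$$
\Phi+\xi\le\{1+\theta/(2G)\}(\Phi'+\xi).
$$
The time axis consists of $G$ disjoint windows, so $\Phi'\le G\Lambda$. In this epoch we therefore have $2(\Phi-\Phi')\le\theta\Lambda+\theta\xi$, and (9) becomes
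$$
(1-\theta)\Lambda\le2\theta(1+\theta)e^\theta\mathcal I+4\xi .
$$
The weights $\Delta_t$ in the last window sum to $\theta/(1+\theta)$. The weighted average of the risks over that window is thus at most
$$
\frac{2e^\theta(1+\theta)^2}{1-\theta}\,\mathcal I+\frac{5\xi}\theta\le(2+\eta)\mathcal I+\frac{5\xi}\theta .
$$
Later epochs do not increase these risks. By convexity, the same bound holds for the average formed in step 3 of the algorithm, apart from a Monte Carlo error of at most $K^2/\tau\le\xi$.

The final projection is onto a convex set that contains $v$. It does not increase the loss, and it makes the loss at most $4V^2$. Section 4.4 arranges that (2) holds throughout with probability at least $1-\xi/(4V^2)$, so failures add at most $\xi$ to the risk. The total is at most $(2+\eta)\mathcal I+7\xi/\theta$, which is (3). ∎

### 4.4. Proof of Theorem 1: the running time

Each law $\mu_j^{*\nu_j}$ has at most $2^{N+1}B_0+1$ support points and can be computed by convolution. One run of a sampler at a given level calls the samplers of the preceding level at most $CTp2^NB_0\tau$ times. This number, and the remaining work in one run, are at most $(D/\delta)^{C_\eta N}$. The recursion has $N$ levels, so one run of any sampler takes time $(D/\delta)^{C_\eta N^2}$.

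To estimate a risk $R_t(v-f)$, simulate the model and run the sampler twice independently, obtaining $f'$ and $f''$. The variable $(v-f')^\top(v-f'')$ is unbiased for the risk and is bounded by $4K^2$ in absolute value. At most $4NT$ risks must be estimated. By Hoeffding's inequality, $(D/\delta)^{C_\eta N}$ repetitions for each give the required accuracy simultaneously, with probability at least $1-\xi/(4V^2)$. Since $N\le C_\eta\log^4(1/\delta)$, the total time is as stated. ∎

### 4.5. Proofs of the corollaries

*Corollary 1.* By the chain rule and independence,
$$
\mathcal I\le H(Z)+\sum_jI(U_j;y\mid Z,U_{-j}).
$$
The first term is at most $s\log(ep/s)$. The $j$th summand vanishes when $Z_j=0$. When $Z_j=1$, it is at most $H(U_j)$, and it is also at most the capacity of the corresponding scalar Gaussian channel. Hence $\mathcal I\le\bar{\mathcal I}$.

Since $\bar{\mathcal I}\ge1$, the first claim follows from Theorem 1 with $\eta/2$ in place of $\eta$ and $\delta=\eta D^{-5}/4$. Under the additional assumption, $\mathcal V\le C_0\sigma^2\bar{\mathcal I}$. We may then take $\delta=\eta/\{4(C_0+1)\}$.

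*Corollary 2.* We use the noise-splitting device of Nemirovski (2000). Draw an independent $\varepsilon'\sim N(0,I_n)$ and, for a small constant $c>0$, set
$$
y_1=y+\sigma\sqrt c\,\varepsilon',\qquad y_2=y-\sigma\varepsilon'/\sqrt c .
$$
The noises in $y_1$ and $y_2$ are independent, with variances $(1+c)\sigma^2$ and $\sigma_2^2=(1+1/c)\sigma^2$. Also $I(\beta^\star;y_1)\le\mathcal I$.

Apply Theorem 1 to $y_1$ under each of the $k$ priors, with $\delta=D^{-5}$. Select the fitted vector $\hat v$ that is closest to $y_2$, and let $v_0$ be the fit under the true prior. Let $\Omega$ be the largest absolute projection of the standardized noise in $y_2$ onto the directions joining $v_0$ to the other fits. Then $E\Omega^2\le C\log(2k)$, and
$$
|\hat v-X\beta^\star|^2-|v_0-X\beta^\star|^2\le2\sigma_2\Omega\,|\hat v-v_0| .
$$
By the triangle inequality, $|\hat v-X\beta^\star|\le|v_0-X\beta^\star|+2\sigma_2\Omega$. Consequently,
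$$
E|\hat v-X\beta^\star|^2\le(1+c)E|v_0-X\beta^\star|^2+Cc^{-2}\sigma^2\log(2k).
$$
Take $c$, and the accuracy parameter used in Theorem 1, to be small multiples of $\eta$.

*Corollary 3.* By Corollary 1 and Markov's inequality, $\beta^\star$ is feasible for the program defining $\hat\beta^{\rm initial}$ with probability at least $1-\pi$. On this event, $b=\hat\beta^{\rm initial}-\beta^\star$ satisfies
$$
\|b_{\mathcal A^c}\|_1\le\|b_{\mathcal A}\|_1,\qquad |Xb|\le2r .
$$
Under (C1) it follows that $|b|\le\lambda$, which proves the first claim.

Theorem 3 of Fan, Xue and Zou (2014) gives the following for the SCAD and the MCP, when $|x_{(j)}|^2\le n$. Fix $\beta^\star$ with $\min_{j\in\mathcal A}|\beta_j^\star|>(a+1)\lambda$, and suppose that the smallest eigenvalue of $X_{\mathcal A}^\top X_{\mathcal A}/n$ is at least $\kappa$. Then the LLA algorithm converges to the oracle estimator after two iterations, except with probability at most
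$$
\Pr\big(\|\hat\beta^{\rm initial}-\beta^\star\|_\infty>\lambda\big)+2p\exp\Big(-\frac{a_1^2n\lambda^2}{2\sigma^2}\Big)+2p\exp\Big(-\frac{n\kappa\lambda^2}{2\sigma^2}\Big).
$$
Apply this conditionally on each $\beta^\star$ that satisfies (C1), and substitute $n\kappa\lambda^2=12\sigma^2\bar{\mathcal I}/\pi$. ∎

## References

Artstein, S., Ball, K., Barthe, F. and Naor, A. (2004). Solution of Shannon's problem on the monotonicity of entropy. *J. Amer. Math. Soc.* **17**.

Azoury, K. and Warmuth, M. (2001). Relative loss bounds for on-line density estimation with the exponential family of distributions. *Mach. Learn.* **43**.

Bayati, M. and Montanari, A. (2011). The dynamics of message passing on dense graphs, with applications to compressed sensing. *IEEE Trans. Inform. Theory* **57**.

Bickel, P., Ritov, Y. and Tsybakov, A. (2009). Simultaneous analysis of Lasso and Dantzig selector. *Ann. Statist.* **37**.

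Birgé, L. and Massart, P. (2001). Gaussian model selection. *J. Eur. Math. Soc.* **3**.

Candès, E. and Plan, Y. (2009). Near-ideal model selection by $\ell_1$ minimization. *Ann. Statist.* **37**.

Chandrasekaran, G., Meka, R. and Stavropoulos, K. (2025). Sparse linear regression is easy on random supports. arXiv:2511.06211.

Courtade, T. (2016). Monotonicity of entropy and Fisher information: A quick proof via maximal correlation. arXiv:1610.04174.

Dembo, A., Kagan, A. and Shepp, L. (2001). Remarks on the maximum correlation coefficient. *Bernoulli* **7**.

Donoho, D., Johnstone, I., Hoch, J. and Stern, A. (1992). Maximum entropy and the nearly black object. *J. R. Stat. Soc. Ser. B* **54**.

Donoho, D. and Tanner, J. (2009). Counting faces of randomly projected polytopes when the projection radically lowers dimension. *J. Amer. Math. Soc.* **22**.

Efron, B. and Stein, C. (1981). The jackknife estimate of variance. *Ann. Statist.* **9**.

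Fan, J. and Li, R. (2001). Variable selection via nonconcave penalized likelihood and its oracle properties. *J. Amer. Statist. Assoc.* **96**.

Fan, J., Liu, H., Sun, Q. and Zhang, T. (2018). I-LAMM for sparse learning. *Ann. Statist.* **46**.

Fan, J., Xue, L. and Zou, H. (2014). Strong oracle optimality of folded concave penalized estimation. *Ann. Statist.* **42**, 819–849.

Gamarnik, D. and Zadik, I. (2022). Sparse high-dimensional linear regression. Estimating squared error and a phase transition. *Ann. Statist.* **50**.

Guo, D., Shamai, S. and Verdú, S. (2005). Mutual information and minimum mean-square error in Gaussian channels. *IEEE Trans. Inform. Theory* **51**.

Lin, H., Mirrokni, V. and Woodruff, D. (2026). The condition-number barrier in sparse least squares. arXiv:2608.02588.

Loh, P.-L. and Wainwright, M. (2017). Support recovery without incoherence: A case for nonconvex regularization. *Ann. Statist.* **45**.

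Mukherjee, S. and Sen, S. (2022). Variational inference in high-dimensional linear regression. *J. Mach. Learn. Res.* **23**.

Nemirovski, A. (2000). Topics in non-parametric statistics. *Lecture Notes in Math.* **1738**.

Tulino, A. and Verdú, S. (2006). Monotonic decrease of the non-Gaussianness of the sum of independent random variables: A simple proof. *IEEE Trans. Inform. Theory* **52**.

Vovk, V. (1990). Aggregating strategies. In *Proc. COLT*.

Wang, Z., Liu, H. and Zhang, T. (2014). Optimal computational and statistical rates of convergence for sparse nonconvex learning problems. *Ann. Statist.* **42**.

Zhang, C.-H. (2010). Nearly unbiased variable selection under minimax concave penalty. *Ann. Statist.* **38**.

Zhang, Y., Wainwright, M. and Jordan, M. (2014). Lower bounds on the performance of polynomial-time algorithms for sparse linear regression. In *Proc. COLT*.
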